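\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{keythm}{Theorem \ref{thm:key}}
\newtheorem*{liethm}{Theorem \ref{thm:lie}}
\newtheorem*{birthm}{Theorem \ref{thm:bir}}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\Bir{Bir}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\cb{\mathrm{cb}}

\title[The Hodge index theorem and noncommutative $L^4$]{Simple Lie groups, the Hodge index theorem and approximation in noncommutative $L^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

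\begin{document}

\begin{abstract}
We prove that an invariant cubic form satisfying the Hodge index inequality gives rise to a semigroup of Fourier multipliers on a group $\Gamma$ that is completely contractive on $L^p(L(\Gamma))$ for $\frac43\le p\le4$. It follows that for lattices in any simple Lie group with restricted root system $A_2$, the space $L^p(L(\Gamma))$ has the operator space approximation property exactly for these $p$. The new cases are $\SL(3,\mathbb H)$ and $E_{6(-26)}$. The method also reaches nonlinear groups. Every countable subgroup of the plane Cremona group over any field, and the birational group of every threefold over a finite field, has an $L^p$-version of the Haagerup property for $\frac43\le p\le4$, and this range is sharp.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
This article concerns approximation properties of the noncommutative $L^p$-spaces associated with higher rank groups. Haagerup and de Laat \cite{HdL}, continuing work of Lafforgue and de la Salle \cite{LdlS}, proved that a connected simple Lie group has the Approximation Property exactly when its real rank is at most one. For a lattice $\Gamma$ in higher rank, they also showed that $L^p(L(\Gamma))$ fails the operator space approximation property (OAP) for $p>12$, and they left open what the true range of $p$ is.

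We first recall what is known. If the ambient group has a closed subgroup locally isomorphic to $\SL(3,\R)$, then the OAP fails outside $[\frac43,4]$ (see \cite{LdlS}, \cite[Section 5]{HdL}). For lattices in $\SL(2d-1,\R)$ it fails when $p>\frac{2d}{d-1}$ \cite{dLdlS}. Positive results are harder to obtain: de la Salle showed that the OAP for $\SL(2d-1,\Z)$ at a single $p\ne2$ implies a form of the Kakeya conjecture in $\R^d$ \cite{dlS}. The work closest to ours is that of Lai and Liu \cite{LL}. They proved the completely contractive approximation property (CCAP) for $\frac43\le p\le4$ and discrete subgroups of $\SL(3,F)$, where $F$ is a local field. Their approximants are cutoffs of matrix entries, averaged over many scales.

In rank one there is a classical mechanism that does not use coordinates. A Lorentzian \emph{quadratic} form produces a conditionally negative definite function $\ell$ \cite{FH}, and then $e^{-t\ell}$ is a semigroup of completely positive multipliers, as for the word length of a free group \cite{H}. A proper function of this kind cannot exist on an infinite group with property (T). We show that a Lorentzian \emph{cubic} form does the same job on $L^4$.

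Call a function $f:\Gamma^3\to\R$ a \emph{cubic kernel} if it is symmetric, left invariant, zero on the diagonal, and conditionally negative definite in two variables whenever the third one is fixed. Its \emph{length} is $\ell(g)=f(e,e,g)$. Everything in this article rests on the following result.

\begin{keythm}
Let $\ell$ be the length of a cubic kernel on a countable group $\Gamma$, and let $\frac43\le p\le4$. Then $e^{-z\ell}$ is a completely contractive Fourier multiplier on $L^p(L(\Gamma))$ whenever $|\arg z|\le\frac\pi6$. If $e^{-t\ell}$ is summable for some $t>0$, then $L^p(L(\Gamma))$ has the CCAP.
\end{keythm}

Applied to the determinant of a Euclidean Jordan algebra of rank three, this settles the question of Haagerup and de Laat for all groups of type $A_2$.

\begin{liethm}
Let $\Gamma$ be a lattice in a connected simple Lie group with restricted root system $A_2$, and let $1<p<\infty$. Then $L^p(L(\Gamma))$ has the OAP if and only if it has the CCAP, if and only if $\frac43\le p\le4$.
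\end{liethm}

The Lie algebras in question are $\mathfrak{sl}(3,\R)$, $\mathfrak{sl}(3,\mathbb C)$, $\mathfrak{sl}(3,\mathbb H)$ and $\mathfrak e_{6(-26)}$. For the first two we obtain a new proof of the result of \cite{LL}.

Triple intersection numbers are a second source of cubic kernels. We say that $\Gamma$ has \emph{property $(\mathrm H_p)$} if the constant function $1$ is a pointwise limit of functions in $c_0(\Gamma)$ that are completely contractive Fourier multipliers on $L^p(L(\Gamma))$. Groups with the Haagerup property have $(\mathrm H_p)$ for every $p$.

\begin{birthm}
Let $\frac43\le p\le4$. The following groups have property $(\mathrm H_p)$:
\begin{enumerate}
\item[(a)] all countable subgroups of $\Bir(S)$, for a surface $S$ over any field;
\item[(b)] the group $\Bir(V)$, for a threefold $V$ over a finite field.
\end{enumerate}
For all other $p\in(1,\infty)$, property $(\mathrm H_p)$ fails for $\Bir(\PP^2_{\mathbb Q})$ and for $\Bir(\PP^3_{\mathbb F_q})$.
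\end{birthm}

As a consequence, the factor $L(\SL(5,\Z))$ does not embed into the von Neumann algebra of any of these groups (Corollary \ref{cor:embed}). For surfaces, the geometric Hodge index theorem underlies the action of $\Bir(S)$ on an infinite-dimensional hyperbolic space \cite{C}. That action need not be proper. We gain properness by passing to a model over a finitely generated field, in the manner of Moriwaki \cite{M}, and this raises the degree of the form from two to three.

These results fall short of a determination of the range of $p$ for all simple Lie groups. In particular, we prove nothing new about $\Sp(2,\R)$, its universal covering group, or $\SL(n,\R)$ with $n\ge4$.

Section \ref{sec:prelim} collects the facts that we need. Theorem \ref{thm:key} is proved in Section \ref{sec:key}. Cubic kernels are constructed for Lie groups in Section \ref{sec:lie} and for birational groups in Section \ref{sec:bir}. These results are combined in Section \ref{sec:main}.

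\section{Preliminaries}\label{sec:prelim}
\subsection{Fourier multipliers}
Let $\Gamma$ be a countable group, and let $L(\Gamma)$ be its von Neumann algebra, with canonical unitaries $\lambda_g$. All traces are denoted by $\tau$. For $\varphi:\Gamma\to\mathbb C$, the Fourier multiplier $m_\varphi$ is given by $\lambda_g\mapsto\varphi(g)\lambda_g$. We use the same symbol for its amplifications.

Let $1<p<\infty$. By \cite{P}, the completely bounded norm of a map on $L^p(L(\Gamma))$ is the supremum over $n$ of its norms on $L^p(M_n\otimes L(\Gamma))$. The space $L^p(L(\Gamma))$ has the CCAP if its identity map is a pointwise limit of completely contractive maps of finite rank. The CCAP implies the OAP.

The conditional expectation onto the von Neumann algebra of a subgroup is completely contractive on $L^p$. Hence, extending a multiplier by zero does not increase its norm, and property $(\mathrm H_p)$ passes to increasing unions. For the same reason, $\|m_\varphi\|_{\cb}\le\sum_g|\varphi(g)|$. By duality, $(\mathrm H_p)$ and $(\mathrm H_{p'})$ are equivalent if $\frac1p+\frac1{p'}=1$.

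\subsection{Conditionally negative definite kernels}
A real symmetric kernel $h$ is \emph{conditionally negative definite} if $\sum_{i,j}c_i\overline{c_j}h(u_i,u_j)\le0$ whenever $\sum_ic_i=0$. In that case, for every point $y$, the kernel
\begin{equation}\label{eq:base}
(u,v)\mapsto h(y,u)+h(y,v)-h(u,v)-h(y,y)
\end{equation}
is positive semidefinite. To see this, take arbitrary $c_i$ and give $y$ the coefficient $-\sum_ic_i$.

A real symmetric bilinear form has \emph{index at most one} if it is not positive definite on any two-dimensional subspace. This condition is preserved under pointwise limits. It holds if the form is negative semidefinite on the kernel of a linear functional. The next lemma is classical (cf.~\cite{FH}).

\begin{lem}\label{lem:lorentz}
Let $B$ have index at most one, and let $\Sigma$ be a set of vectors with $B(u,v)>0$ for all $u,v\in\Sigma$. Then $\log B$ is conditionally negative definite on $\Sigma$.
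\end{lem}
\begin{proof}
Fix $o\in\Sigma$. The form $B$ is negative semidefinite on $o^\perp$, and this space contains $\hat u=u/B(u,o)-o/B(o,o)$ for every $u\in\Sigma$. Hence, the kernel $\kappa(u,v)=-B(o,o)B(\hat u,\hat v)$ is positive semidefinite. We have
\[
B(u,v)=\frac{B(u,o)B(v,o)}{B(o,o)}\,(1-\kappa(u,v)).
\]
It follows that $\kappa(u,u)<1$, so $|\kappa|<1$. The kernel $-\log(1-\kappa)=\sum_{n\ge1}\kappa^n/n$ is positive semidefinite, and the other terms of $\log B$ depend on at most one variable.
\end{proof}

\subsection{Intersection numbers}\label{subsec:int}
Varieties are assumed to be projective and geometrically integral. We use the following facts.

\smallskip
(I1) Let $W$ be a variety of dimension $n\ge2$, and let $L_1,\dots,L_{n-2}$ be nef line bundles. Then the form $(D,E)\mapsto D\cdot E\cdot L_1\cdots L_{n-2}$ has index at most one. For ample $L_i$, this reduces by Bertini's theorem to the Hodge index theorem for surfaces, and the nef case is a limit of the ample case. Moreover, nef line bundles satisfy $(L_1\cdots L_n)^n\ge(L_1^n)\cdots(L_n^n)$ (see \cite[Section 1.6]{Laz}).

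\smallskip
(I2) Let $W$ be a normal integral scheme of dimension $n\ge2$ that is flat and projective over $\Z$. Arithmetic intersection numbers of $n$ hermitian line bundles on $W$ are symmetric, multilinear, unchanged by birational pullback, and nonnegative on nef bundles. If $L_1,\dots,L_{n-2}$ are nef hermitian line bundles, then $(D,E)\mapsto D\cdot E\cdot L_1\cdots L_{n-2}$ has index at most one.

Indeed, suppose that the $L_i$ are also big on the generic fibre $W_{\mathbb Q}$. The arithmetic Hodge index theorem of Yuan and Zhang \cite{YZ} states that $D^2\cdot L_1\cdots L_{n-2}\le0$ whenever the geometric intersection number $D\cdot L_1\cdots L_{n-2}$ on $W_{\mathbb Q}$ is zero. This is one linear condition on $D$. The general case follows by adding a small ample bundle to each $L_i$ and passing to the limit.

\smallskip
(I3) A projective space over a finite field has only finitely many closed integral subschemes of bounded degree. A projective space over $\Z$ has only finitely many flat closed integral subschemes of bounded degree and bounded height \cite[Theorem 3.2.5]{BGS}. The height of an $n$-dimensional subscheme is the $n$-fold arithmetic self-intersection of $\mathcal O(1)$ with the Fubini--Study metric.

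\subsection{Rigidity of Schur multipliers}\label{subsec:rigid}
Two known obstructions are needed.

\smallskip
(R1) Let $\Gamma$ be a lattice in a connected simple Lie group that has a closed subgroup locally isomorphic to $\SL(3,\R)$. Then $L^p(L(\Gamma))$ fails the OAP for $p\notin[\frac43,4]$ (see \cite{LdlS} and the end of \cite[Section 5]{HdL}).

\smallskip
(R2) Let $r=3$ and $p>4$, or let $r=5$ and $p>3$. Let $\Lambda$ be a lattice in $G=\SL(r,\R)$. Then no sequence $\psi_n\in c_0(\Lambda)$ converges pointwise to $1$ while the Schur multipliers with symbols $\psi_n(s^{-1}t)$ are completely contractive on the Schatten class $S^p$.

Indeed, inducing $\psi_n$ to $G$ as in the proof of \cite[Theorem 2.5]{LdlS} and averaging over $\mathrm{SO}(r)$ on both sides gives bi-invariant functions in $C_0(G)$ that converge pointwise to $1$ and are contractive Schur multipliers on $S^p(L^2(G))$. Such functions obey a uniform decay estimate along a ray in $G$, by \cite[Lemma 5.2]{LdlS} for $r=3$ and by \cite{dLdlS} for $r=5$. This is a contradiction.

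\section{Cubic kernels give contractive semigroups on $L^4$}\label{sec:key}
\begin{dfn}\label{dfn:cubic}
A \emph{cubic kernel} on $\Gamma$ is a symmetric function $f:\Gamma^3\to\R$ such that
\begin{enumerate}
\item[(i)] $f(ga,gb,gc)=f(a,b,c)$ for all $g,a,b,c\in\Gamma$, and $f(e,e,e)=0$;
\item[(ii)] the kernel $f(a,\cdot,\cdot)$ is conditionally negative definite for every $a\in\Gamma$.
\end{enumerate}
The function $\ell(g)=f(e,e,g)$ is called its \emph{length}.
\end{dfn}
By \eqref{eq:base}, the kernel
\begin{equation}\label{eq:k}
k_{a,c}(u,v)=f(a,c,u)+f(a,c,v)-f(a,u,v)-f(a,c,c)
\end{equation}
is positive semidefinite for all $a,c\in\Gamma$. Since $f(e,g,g)=\ell(g^{-1})$, the inequality $k_{e,e}(g,g)\ge0$ says that
\begin{equation}\label{eq:inv}
\ell(g^{-1})\le2\ell(g).
\end{equation}
Applying this twice gives $\ell(g)\le4\ell(g)$, so $\ell\ge0$.

The aim of this section is the following theorem.

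\begin{thm}\label{thm:key}
Let $\ell$ be the length of a cubic kernel on a countable group $\Gamma$, and let $\frac43\le p\le4$. Then $e^{-z\ell}$ is a completely contractive Fourier multiplier on $L^p(L(\Gamma))$ whenever $|\arg z|\le\frac\pi6$. If $e^{-t\ell}$ is summable for some $t>0$, then $L^p(L(\Gamma))$ has the CCAP.
\end{thm}

It follows from an inequality for the generator of the semigroup.

\begin{prp}\label{prp:sector}
Let $M$ be a von Neumann algebra with a normal faithful tracial state, and let $x=\sum_gx_g\otimes\lambda_g$ be a finite sum with $x_g\in M$. Then the number $E(x)=\tau(m_\ell(x)x^*xx^*)$ satisfies
\[
|\im E(x)|\le\sqrt3\,\re E(x).
\]
\end{prp}

Before proving the proposition, we show how the theorem follows from it.

\begin{proof}[Proof of Theorem \ref{thm:key} using Proposition \ref{prp:sector}]
Let $|\arg z|\le\frac\pi6$, let $x$ be a finite sum as above, and put $x_t=m_{\exp(-tz\ell)}(x)$ for $t\ge0$. The proposition places $E(x_t)$ in the sector $|\arg w|\le\frac\pi3$. Hence,
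\[
\frac{d}{dt}\|x_t\|_4^4=-4\re\bigl(zE(x_t)\bigr)\le0.
\]
Finite sums are dense, so $e^{-z\ell}$ is contractive on $L^4(M\mathbin{\bar\otimes}L(\Gamma))$. Its adjoint for the pairing $\tau(xy^*)$ is the multiplier $e^{-\bar z\ell}$. This gives the case $p=\frac43$, and interpolation gives the exponents in between. Taking $M=M_n$ proves the first assertion.

For the second assertion we use analytic continuation, a familiar device in the theory of weak amenability. Let $\mathcal M$ be the Banach space of completely bounded Fourier multipliers on $L^p(L(\Gamma))$, and let $\mathcal M_0$ be the closure of the finitely supported ones. The norm of $\varphi\in\mathcal M$ is the supremum of $|\tau(m_\varphi(x)y^*)|$ over finite sums $x,y$ with matrix coefficients and $\|x\|_p,\|y\|_{p'}\le1$. For $\varphi=e^{-z\ell}$, each $\tau(m_\varphi(x)y^*)$ is an entire function of $z$ that is bounded by $1$ on the open sector $\Delta=\{|\arg z|<\frac\pi6\}$. By Cauchy's inequalities, the Taylor series of $z\mapsto e^{-z\ell}$ converges in $\mathcal M$ on every disc in $\Delta$. So this map is holomorphic from $\Delta$ to $\mathcal M$.

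If $\re z$ is large, then $e^{-z\ell}$ is summable and belongs to $\mathcal M_0$. The induced holomorphic map $\Delta\to\mathcal M/\mathcal M_0$ vanishes on an open set, and hence everywhere. Thus, for all $t,\varepsilon>0$ there is a finitely supported $\psi$ within distance $\varepsilon$ of $e^{-t\ell}$ in $\mathcal M$. The maps $(1+\varepsilon)^{-1}m_\psi$ are complete contractions of finite rank. As $t,\varepsilon\to0$, they converge to the identity on finite sums, and hence on $L^p(L(\Gamma))$.
\end{proof}

We now turn to Proposition \ref{prp:sector}. As usual for fourth moments, we expand the trace as a sum over quadrilaterals. Fix $x$, write $x(a,b)=x_{a^{-1}b}$, and put
\[
w(a,a',b,b')=\tau\bigl(x(a,b)\,x(a',b)^*\,x(a',b')\,x(a,b')^*\bigr).
\]
The group $\Gamma$ acts freely on $\Gamma^4$ by left multiplication. The function $w$ is invariant and is supported on finitely many orbits. For a real invariant function $F$ of $(a,a',b,b')$, define
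\[
[F]=\sum_{\Gamma\backslash\Gamma^4}F\,w.
\]
The map $(a,a',b,b')\mapsto(a^{-1}b,\,a'^{-1}b,\,a'^{-1}b',\,a^{-1}b')$ identifies the orbits with the solutions of $g_1g_2^{-1}g_3g_4^{-1}=e$. Therefore,
\[
E(x)=[f(a,a,b)].
\]

\begin{lem}\label{lem:reflection}
\begin{enumerate}
\item[(i)] Interchanging $a$ and $a'$ in $F$, or interchanging $b$ and $b'$, replaces $[F]$ by its complex conjugate.
\item[(ii)] If $F$ is a positive semidefinite kernel in $(b,b')$ for all fixed $a,a'$, then $[F]\ge0$. The same holds with the two pairs interchanged.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\xi_b=x(a,b)x(a',b)^*$ and $\eta_a=x(a,b')^*x(a,b)$. By the trace property,
\[
w=\tau(\xi_b\xi_{b'}^*)=\tau(\eta_a\eta_{a'}^*).
\]
So $w$ is a positive semidefinite kernel in each pair when the other pair is fixed. In particular it is hermitian in each pair, which gives (i).

For (ii), choose orbit representatives with $a=e$. For each $a'$, the sum over $b,b'$ is the sum of the entries of a Schur product of two finite positive semidefinite matrices, so it is nonnegative. For the other pair, choose representatives with $b=e$.
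\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:sector}]
Write $E=E(x)$, and put
\[
X=[f(a,a',b)],\quad Y=[f(a,b,b')],\quad D=[f(a,a',a')],\quad D'=[f(b,b',b')].
\]
The function defining $X$ is symmetric in $a,a'$, and the one defining $Y$ is symmetric in $b,b'$. By Lemma \ref{lem:reflection}(i), both $X$ and $Y$ are real. The function defining $D$ is nonnegative and does not depend on $b,b'$, so $D\ge0$ by Lemma \ref{lem:reflection}(ii). Likewise $D'\ge0$. Using Lemma \ref{lem:reflection}(i) again, we get
\[
[f(a,a',b')]=X,\quad[f(a',b,b')]=Y,\quad[f(a,a,a')]=D,\quad[f(a,a,b')]=\overline E.
\]
Now apply Lemma \ref{lem:reflection}(ii) to three of the kernels \eqref{eq:k}. Since $f$ is symmetric, this gives
\begin{align*}
P_1&:=[k_{a,a}(b,b')]=2\re E-Y\ge0,\\
P_2&:=[k_{a,a'}(b,b')]=2X-Y-D\ge0,\\
P_3&:=[k_{b,b'}(a,a')]=2Y-X-D'\ge0.
\end{align*}
Eliminating $X$ and $Y$, we obtain the identity
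\begin{equation}\label{eq:identity}
6\re E=3P_1+P_2+2P_3+D+2D',
\end{equation}
in which every term on the right is nonnegative.

It remains to estimate the imaginary part. By \eqref{eq:k},
\[
[k_{a,a}(b,a')]=E+D-X,\qquad[k_{a,a}(a',a')]=D.
\]
Take representatives with $a=e$, and write $k_{e,e}(u,v)=\langle\zeta_u,\zeta_v\rangle$ with vectors $\zeta_u$ in a Hilbert space. With $\xi_b=x(e,b)x(a',b)^*\in L^2(M)$, we have
\[
[k_{a,a}(b,a')]=\sum_{a'}\Bigl\langle\sum_b\zeta_b\otimes\xi_b,\ \zeta_{a'}\otimes\sum_{b'}\xi_{b'}\Bigr\rangle.
\]
Summed over $a'$, the squared norms of the vectors on the left give $P_1$, and those of the vectors on the right give $D$. As $D-X$ is real, the Cauchy--Schwarz inequality and \eqref{eq:identity} yield
\[
|\im E|\le\sqrt{P_1D}\le\frac{3P_1+D}{2\sqrt3}\le\sqrt3\,\re E.\qedhere
\]
\end{proof}

\begin{rmk}\label{rmk:inverse}
The multiplier $x\mapsto m_\varphi(x^*)^*$ has symbol $\overline{\varphi(g^{-1})}$. Hence, Theorem \ref{thm:key} also holds for the function $g\mapsto\ell(g^{-1})$.
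\end{rmk}

\begin{cor}\label{cor:proper}
Suppose that the length of a cubic kernel on $\Gamma$ is proper, i.e., that all sets $\{\ell\le R\}$ are finite. Then $\Gamma$ has $(\mathrm H_p)$ for $\frac43\le p\le4$.
\end{cor}
\begin{proof}
Use the functions $e^{-\ell/n}$.
\end{proof}

\section{Noncommutative $L^p$-spaces associated with groups of type $A_2$}\label{sec:lie}
In this section, $G$ is a connected simple Lie group with restricted root system $A_2$. Its Lie algebra is one of the four listed in Section \ref{sec:intro} (see \cite[Appendix C]{Kn}). The maximal compactly embedded subalgebras are $\mathfrak{so}(3)$, $\mathfrak{su}(3)$, $\mathfrak{sp}(3)$ and $\mathfrak f_4$. They are semisimple, so $G$ has finite center.

\begin{thm}\label{thm:A2}
For every discrete subgroup $\Gamma$ of $G$ and $\frac43\le p\le4$, the space $L^p(L(\Gamma))$ has the CCAP.
\end{thm}

We use the following description of the symmetric space of $G$ (see \cite{FK}). Let $J$ be the Jordan algebra of hermitian $3\times3$ matrices over $\R$, $\mathbb C$, $\mathbb H$ or the octonions, according to the four cases, and let $I$ be its unit. Every $y\in J$ has three real eigenvalues $y_1\ge y_2\ge y_3$. Their sum $\tr y$ is a linear form, their product $\det y$ is a cubic form, and $\tr(y^2)=\sum_iy_i^2$ is a positive definite quadratic form. Put
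\[
\mathcal X=\{y\in J\mid y_3>0,\ \det y=1\}.
\]
Through its adjoint group, $G$ acts linearly on $J$ and preserves $\det$. It acts transitively on $\mathcal X$, with compact stabilizers. This identifies $\mathcal X$ with the symmetric space of $G$, and $d(I,y)^2=\sum_i(\log y_i)^2$.

Let $N$ be the symmetric trilinear form on $J$ with $N(y,y,y)=\det y$.

\begin{lem}\label{lem:jordan}
The formula $f(a,b,c)=\log N(aI,bI,cI)$ defines a cubic kernel on $\Gamma$. Its length is $\ell(g)=\log\bigl(\frac13\tr(gI)\bigr)$.
\end{lem}
\begin{proof}
Expanding $\det(I+ty)=\prod_i(1+ty_i)$ and polarizing, we find
\[
N(I,I,y)=\tfrac13\tr y,\qquad N(I,y,z)=\tfrac16\bigl(\tr y\,\tr z-\tr(y\circ z)\bigr).
\]
The form $N(I,\cdot,\cdot)$ is negative definite on $\{\tr y=0\}$, so it has index at most one. For $y,z\in\mathcal X$ we have
\[
\tr(y\circ z)\le\bigl(\tr(y^2)\tr(z^2)\bigr)^{1/2}<\tr y\,\tr z,
\]
so $N(I,y,z)>0$. By Lemma \ref{lem:lorentz}, the kernel $\log N(I,\cdot,\cdot)$ is conditionally negative definite on $\mathcal X$. Since $N$ is $G$-invariant, the same is true with any point of $\mathcal X$ in place of $I$. The other conditions of Definition \ref{dfn:cubic} are immediate.
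\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A2}]
Let $g\in\Gamma$ and $y=gI$. Then $\log y_1\le\ell(g)+\log3$. Since $y_1y_2y_3=1$, we also have $|\log y_i|\le2\log y_1$. Hence,
\[
d(I,gI)\le3(\ell(g)+\log3).
\]
The volume of balls in $\mathcal X$ grows at most exponentially, and $\Gamma$ acts properly on $\mathcal X$. So the number of $g\in\Gamma$ with $\ell(g)\le R$ is $O(e^{CR})$ for some $C$. Thus $e^{-t\ell}$ is summable for $t>C$, and Theorem \ref{thm:key} applies.
\end{proof}

\section{Noncommutative $L^p$-spaces associated with birational groups}\label{sec:bir}
\subsection{Threefolds}
Let $V$ be a variety of dimension three over a field, let $H$ be an ample line bundle on $V$, and let $\Gamma$ be a countable subgroup of $\Bir(V)$. For a nonempty finite set $F\subset\Gamma$, let $W_F\subset V^F$ be the closure of the image of the rational map $v\mapsto(g^{-1}v)_{g\in F}$. Each projection $W_F\to V$ is a birational morphism. Let $H_g$ be the pullback of $H$ under the projection with index $g$. It is nef, and $H_g^3=H^3$. Put
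\[
N(a,b,c)=H_a\cdot H_b\cdot H_c\qquad(a,b,c\in F).
\]
By the projection formula, this number does not depend on $F$. It is left invariant, because $W_{gF}$ coincides with $W_F$ after relabelling the factors. The degree of $g$ is $\deg g=N(e,e,g^{-1})/H^3$. For $V=\PP^3$ and $H=\mathcal O(1)$, this is the common degree of the coprime forms that define $g$.

\begin{prp}\label{prp:threefold}
The function $f=\log(N/H^3)$ is a cubic kernel on $\Gamma$. Consequently, $\deg^{-t}$ is a completely contractive Fourier multiplier on $L^p(L(\Gamma))$ for all $t>0$ and $\frac43\le p\le4$. If the ground field is finite, then the length of $f$ is proper.
\end{prp}
\begin{proof}
By (I1), we have $N\ge H^3>0$, and the form $(D,E)\mapsto H_a\cdot D\cdot E$ on $W_F$ has index at most one. By Lemma \ref{lem:lorentz}, $f$ is a cubic kernel. Since $\log\deg g=\ell(g^{-1})$, the second assertion follows from Theorem \ref{thm:key} and Remark \ref{rmk:inverse}.

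The variety $W_{\{e,g\}}\subset V\times V$ is the graph of $g^{-1}$, and its degree is
\[
(H_e+H_g)^3=H^3\bigl(2+3e^{\ell(g)}+3e^{\ell(g^{-1})}\bigr).
\]
By \eqref{eq:inv}, a bound on $\ell(g)$ bounds this degree. Over a finite field, (I3) leaves only finitely many possible graphs, and $g$ is determined by its graph.
\end{proof}

\subsection{Surfaces}
\begin{prp}\label{prp:surface}
Let $S$ be a variety of dimension two over any field. Every finitely generated subgroup $\Gamma$ of $\Bir(S)$ has a cubic kernel with proper length.
\end{prp}
\begin{proof}
The surface, the generators of $\Gamma$ and their inverses are defined over a finitely generated field $K$. After adjoining a variable if necessary, $K$ is infinite. Embed $S$ in $\PP^s_K$. Choose a closed integral subscheme $B\subset\PP^r$ with function field $K$. Here and below, projective spaces are taken over the prime field if $K$ has positive characteristic, and over $\Z$ otherwise. Put $m=\dim B\ge1$.

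In characteristic zero, all line bundles are hermitian and all intersection numbers are arithmetic. We give $\mathcal O(1)$ the Fubini--Study metric, for which it is nef. Let $T$ be the trivial bundle with the constant metric $\|1\|=\exp(-1)$. It is nef, and intersecting with $T$ computes the geometric intersection number of the remaining bundles on the fibre over $\mathbb Q$. In positive characteristic, we put $T=0$. In both cases, let $P=\mathcal O_{\PP^r}(1)+T$.

For a nonempty finite set $F\subset\Gamma$, let $W_F$ be the normalization of the closure in $(\PP^s)^F\times B$ of the image of $S$ under $(g^{-1})_{g\in F}$. It has dimension $m+2$. Let $A_g$ be the pullback of $\mathcal O(1)$ from the factor with index $g$, and put $L_g=A_g+P$. Define
\[
N(a,b,c)=L_a\cdot L_b\cdot L_c\cdot P^{m-1}\qquad(a,b,c\in F).
\]
As before, $N$ is symmetric, left invariant and independent of $F$. We can apply (I2) to $W_F$ in characteristic zero. In positive characteristic we can apply (I1), viewing $W_F$ as a variety over its field of constants.

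Firstly, we check that
\begin{equation}\label{eq:positive}
N(a,b,c)\ge L_a\cdot L_b\cdot P^m\ge1.
\end{equation}
The first inequality holds because $L_c-P$ is nef. For the second one, let $\delta$ be the intersection number of $L_a$ and $L_b$ on the fibre of $W_F$ over $K$. This is a positive integer, by (I1). In positive characteristic, $L_a\cdot L_b\cdot P^m=\delta\deg B$. In characteristic zero, $P-T$ is nef, so
\[
L_a\cdot L_b\cdot P^m\ge L_a\cdot L_b\cdot P^{m-1}\cdot T=\delta\deg B_{\mathbb Q}.
\]
This proves \eqref{eq:positive}. The form $(D,E)\mapsto D\cdot E\cdot L_a\cdot P^{m-1}$ has index at most one. By Lemma \ref{lem:lorentz}, the function $f=\log(N/N(e,e,e))$ is a cubic kernel.

Secondly, we prove that its length $\ell$ is proper. Suppose that $\ell(g)\le R$. On $W_{\{e,g\}}$, put $Q=L_e+L_g$ and
\[
s_j=Q^j\cdot P^{m+2-j}\qquad(2\le j\le m+2).
\]
By \eqref{eq:positive}, and because $Q-P$ is nef, we have $1\le s_2\le s_3\le\dots\le s_{m+2}$. By \eqref{eq:inv},
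\[
s_3=N(e,e,e)\bigl(2+3e^{\ell(g)}+3e^{\ell(g^{-1})}\bigr)
\]
is bounded in terms of $R$. For $3\le j\le m+1$, the form
\[
(D,E)\mapsto D\cdot E\cdot Q^{j-1}\cdot P^{m+1-j}
\]
has index at most one. Evaluating it on $P$ and $Q$ gives $s_{j-1}s_{j+1}\le s_j^2$. Hence, $s_{j+1}/s_j\le s_3/s_2\le s_3$, and it follows that $s_{m+2}\le s_3^m$.

Now embed $\PP^s\times\PP^s\times\PP^r$ in a projective space by the Segre map. The pullback of $\mathcal O(1)$, including its metric, is $U=A_e+A_g+\mathcal O_{\PP^r}(1)$. Both $Q-U$ and $Q-T$ are nef. Therefore, $U^{m+2}$ and $U^{m+1}\cdot T$ are at most $s_{m+2}$. So the closure of the graph of $g^{-1}$ has bounded degree, and in characteristic zero also bounded height. By (I3), there are only finitely many such $g$.
\end{proof}

\section{Main results}\label{sec:main}
We now combine the preceding results with the obstructions of Section \ref{subsec:rigid}.

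\begin{thm}\label{thm:lie}
Let $\Gamma$ be a lattice in a connected simple Lie group with restricted root system $A_2$, and let $1<p<\infty$. Then $L^p(L(\Gamma))$ has the OAP if and only if it has the CCAP, if and only if $\frac43\le p\le4$.
\end{thm}
\begin{proof}
For $\frac43\le p\le4$, the CCAP holds by Theorem \ref{thm:A2}, and it implies the OAP. Each of the four Lie algebras contains $\mathfrak{sl}(3,\R)$. The corresponding analytic subgroup is closed, because the ambient group has finite center. By (R1), the OAP fails for all other $p$.
\end{proof}

The next lemma adapts the passage from completely bounded maps to Schur multipliers used in \cite{LdlS}.

\begin{lem}\label{lem:embed}
Let $r$, $p$ and $\Lambda$ be as in (R2), with $p<\infty$. If $\Gamma$ has $(\mathrm H_p)$, then there is no unital trace-preserving embedding of $L(\Lambda)$ into $L(\Gamma)$.
\end{lem}
\begin{proof}
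Suppose that there is one, and let $u_s$, $s\in\Lambda$, be the images of the canonical unitaries. Let $\varphi_n\in c_0(\Gamma)$ be as in the definition of $(\mathrm H_p)$, and put
\[
\psi_n(s)=\tau\bigl(m_{\varphi_n}(u_s)u_s^*\bigr).
\]
On $L^2(L(\Gamma))$, the operators $m_{\varphi_n}$ are compact contractions that converge strongly to the identity, and the $u_s$ are orthonormal. Hence, $\psi_n\in c_0(\Lambda)$ and $\psi_n\to1$ pointwise.

Let $y=(y_{st})$ be a finite matrix indexed by $\Lambda$, with matrix entries. Conjugating $y\otimes1$ by the diagonal unitary $(u_s)_s$ gives $(y_{st}\otimes u_{s^{-1}t})$. Apply $m_{\varphi_n}$, undo the conjugation, and apply $\tau$ to the second tensor factor. Each step is contractive for the $p$-norm, and the result is $(\psi_n(s^{-1}t)y_{st})$. This contradicts (R2).
\end{proof}

\begin{thm}\label{thm:bir}
Let $\frac43\le p\le4$. The following groups have property $(\mathrm H_p)$:
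\begin{enumerate}
\item[(a)] all countable subgroups of $\Bir(S)$, for a surface $S$ over any field;
\item[(b)] the group $\Bir(V)$, for a threefold $V$ over a finite field.
\end{enumerate}
For all other $p\in(1,\infty)$, property $(\mathrm H_p)$ fails for $\Bir(\PP^2_{\mathbb Q})$ and for $\Bir(\PP^3_{\mathbb F_q})$.
\end{thm}
\begin{proof}
For finitely generated groups, (a) follows from Proposition \ref{prp:surface} and Corollary \ref{cor:proper}. The general case follows by passing to an increasing union. Part (b) follows from Proposition \ref{prp:threefold} and Corollary \ref{cor:proper}.

The group $\SL(3,\Z)$ acts faithfully on $\PP^2_{\mathbb Q}$ by projective transformations, and on $\PP^3_{\mathbb F_q}$ by monomial birational maps. By Lemma \ref{lem:embed} with $r=3$, neither birational group has $(\mathrm H_p)$ for $p>4$. The case $p<\frac43$ follows by duality.
\end{proof}

\begin{cor}\label{cor:embed}
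Let $\Gamma$ be a group as in Theorem \ref{thm:A2} or in Theorem \ref{thm:bir}(a) or (b). For no lattice $\Lambda$ in $\SL(5,\R)$ is there a unital trace-preserving embedding of $L(\Lambda)$ into $L(\Gamma)$.
\end{cor}
\begin{proof}
All these groups have $(\mathrm H_4)$. For those of Theorem \ref{thm:A2}, this holds because the length in Lemma \ref{lem:jordan} is proper. Apply Lemma \ref{lem:embed} with $r=5$ and $p=4$.
\end{proof}

For the birational groups we have proved $(\mathrm H_p)$ but not the CCAP, since the lengths constructed in Section \ref{sec:bir} need not satisfy the summability condition of Theorem \ref{thm:key}. For $\SL(n,\R)$, the logarithm of the mixed discriminant is a kernel in $n$ variables with the properties of Definition \ref{dfn:cubic}. The elimination that leads to \eqref{eq:identity} is specific to three variables, however, and we do not know a substitute for it when $n\ge4$.

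\end{document}
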